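\documentclass[a4paper,UKenglish,numberwithinsect]{lipics-v2016}

\usepackage{microtype}

\title{On generic algebras, tensors and $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\maketitle

\begin{abstract}
A binding tensor satisfies Strassen's equations for minimal border rank exactly when it is equivalent to the multiplication in a commutative algebra.
For all large $n$ we determine the dimension and the largest components of the variety of $n$-dimensional commutative algebras.
The general algebra in these components consists of an arbitrary partially symmetric tensor and carries no further structure.

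The same argument applies to finite $p$-groups.
We prove that in all but a $p^{-n^2/20}$ fraction of the groups of order $p^n$ the Frattini subgroup is central and elementary abelian,
and that the number of these groups is $p^{\frac{2}{27}n^3-\frac{4}{9}n^2+o(n^2)}$.
In particular, the error term in the Higman--Sims formula is $O(n^2)$, as conjectured by Sims.
\end{abstract}

\section{Introduction}

The multiplication in an algebra $A$ of dimension $n$ is a tensor in $A^*\otimes A^*\otimes A$.
Commutative algebra structures on a fixed $n$-dimensional space form a variety $\mathbf{C}_n$.
Bl\"aser and Lysikov~\cite{BL} showed that a binding tensor has minimal border rank iff it is equivalent to a smoothable algebra, that is, to a point of one particular component of $\mathbf{C}_n$, which has dimension $n^2$.
The standard test for minimal border rank is given by Strassen's equations~\cite{Strassen,LM}, and among binding tensors it accepts all of $\mathbf{C}_n$.
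This leads to the question of how large $\mathbf{C}_n$ is and what its typical points look like.

There is a simple way to turn a tensor into an algebra.
A surjective symmetric bilinear map $V\times V\to W$ defines a multiplication on $k\oplus V\oplus W$ in which $W$ annihilates $V\oplus W$.
The result is a local algebra whose maximal ideal satisfies $\fm^3=0$.
These algebras were studied by Shafarevich~\cite{Shafarevich}, and they form families of dimension about $\frac{2}{27}n^3$.
Poonen~\cite{Poonen} proved that $\dim\mathbf{C}_n=\frac{2}{27}n^3+O(n^{8/3})$.
Neretin~\cite{Neretin} obtained estimates with the same error term for associative and Lie algebras, and Blackburn and McLean~\cite{BM} count finite commutative rings with error term $O(n^{5/2})$.
Such estimates leave open whether there are still larger families of algebras with a deeper structure.

Our first result is that there are none.
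For all large $n$,
\[
\dim\mathbf{C}_n=2n-1+\max_d\ (n-1-d)\,\frac{d(d+3)}{2},
\]
and the algebras which do not come from a tensor in the way just described form a subset of codimension at least $n^2/20$ (Theorem~\ref{thm-algebras}).
This also gives the exact dimension of the set of binding solutions of Strassen's equations, and of the Hilbert scheme of $n$ points in an affine space of large dimension.

The estimates quoted above are modelled on the enumeration of finite $p$-groups, where the same question has been open for longer.
Let $g(p^n)$ be the number of isomorphism classes of groups of order $p^n$.
Alternating tensors give rise to groups of \emph{$p$-class at most $2$}, in which the Frattini subgroup is central and elementary abelian.
Higman~\cite{Higman} counted them and obtained $\log_p g(p^n)\ge\frac{2}{27}n^3-\frac49n^2$.
Sims~\cite{Sims} proved the upper bound $\frac{2}{27}n^3+O(n^{8/3})$ and conjectured that the error term is $O(n^2)$.
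The best error term known to us is $O(n^{5/2})$, due to Newman and Seeley (see~\cite[Ch.~5]{BNV}).
A stronger conjecture says that almost all groups of order $p^n$ have $p$-class $2$; see~\cite{Mann} and~\cite[Ch.~22]{BNV} for these questions.
We prove both conjectures, uniformly in $p$, and show that Higman's bound is sharp up to $o(n^2)$ (Theorem~\ref{thm-groups}).

We follow Sims in building an algebra or a group layer by layer, and in controlling the deep layers by a small set of generators.
In his argument these generators have to span the whole second layer, which costs about $\sqrt n$ generators even for a generic tensor.
The new point is that they only have to span the part of the second layer that can be continued to a third one.
We call this part the \emph{core} of the tensor.
It is zero for a generic tensor, and each of its dimensions loses more parameters than all deeper layers can regain.
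We make no attempt to optimize the threshold for $n$, and our results do not describe the smoothable component itself.

\section{Preliminaries}

\subsection{Notation and basic definitions}

Algebras are associative, commutative and unital, over an algebraically closed field $k$ of arbitrary characteristic.
For groups the ground field is $\mathbb{F}_p$.
To treat both cases at once, we define the \emph{size} of a set of subspaces or linear maps as the dimension of its Zariski closure over $k$, and as $\log_p$ of its cardinality over $\mathbb{F}_p$.
The set of $a$-dimensional subspaces of a $b$-dimensional space has size between $a(b-a)$ and $a(b-a)+2$.
Taking a union of polynomially many sets adds $O(\log n)$ to the size, so we can fix numerical invariants when we count.

Implicit constants and thresholds for $n$ never depend on $k$ or $p$.
The letter $V$ denotes a space of dimension $d$, and $M=\binom{d+1}{2}$.

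\subsection{Algebras and their tensors}

Let $\mathbf{C}_n\subset (k^n)^*\otimes(k^n)^*\otimes k^n$ be the set of algebra structures on $k^n$.
An algebra is \emph{smoothable} if it lies in the closure of the isomorphism class of $k\times\dots\times k$.
A tensor of format $n\times n\times n$ is \emph{binding} if it has a slice of rank $n$ in each of the first two directions.
Two tensors of this format are \emph{equivalent} if they lie in one $\GL_n^3$-orbit.

\begin{lemma}[Bl\"aser and Lysikov~\cite{BL}]
Every binding tensor is equivalent to a bilinear map with an identity element.
It has border rank $n$ iff it is equivalent to a smoothable algebra.
\end{lemma}

For a bilinear map with an identity element, Strassen's equations say that $x(yz)=y(xz)$, which amounts to commutativity and associativity.
So the set $\mathbf{S}_n$ of binding solutions of these equations is $\GL_n^3\cdot\mathbf{C}_n$.

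\subsection{Three classical facts}

The first fact is a consequence of Macaulay's bound on the growth of Hilbert functions.

\begin{lemma}[Macaulay, see~{\cite[Thm.~4.2.10]{BH}}]\label{lem-macaulay}
Let $S$ be a polynomial ring, $j\ge2$, and let $U\subset S_j$ have codimension $h$.
Then $S_1U$ has codimension $O(h^{3/2})$ in $S_{j+1}$, with an absolute constant.
\end{lemma}

\begin{lemma}[Flanders~\cite{Flanders}]\label{lem-flanders}
Let $a$ be an element of maximal rank in a linear space of linear maps over an infinite field.
Then $b(\ker a)\subset\operatorname{im}a$ for every $b$ in this space.
\end{lemma}

\begin{lemma}[Magnus and Witt, see~{\cite[Part~I, Ch.~IV]{Serre}}]
Let $\gamma_1\supset\gamma_2\supset\cdots$ be the lower central series of a free group of rank $d$.
Then $\bigoplus_j\gamma_j/\gamma_{j+1}$ is the free Lie ring on $d$ generators.
\end{lemma}

\section{Prolongations of tensors}

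Let $\mathcal{B}$ be either the space of symmetric or the space of alternating bilinear forms on $V$, and let $m=\dim\mathcal{B}$.
We identify a surjective bilinear map $V\times V\to W$ of the corresponding kind with its space of slices $\cW=W^*\subset\mathcal{B}$, and put $e=\dim\cW$.

\begin{definition}
A \emph{prolongation} of $\cW$ is a linear map $V\to\cW$, $u\mapsto\varphi_u$, such that
\[
\varphi_u(v,w)=\varphi_v(u,w)\quad\text{or}\quad\varphi_u(v,w)+\varphi_v(w,u)+\varphi_w(u,v)=0
\]
in the symmetric or the alternating case, respectively.
The \emph{core} of $\cW$ is the sum of the images of all prolongations. Its dimension is denoted by $f$.
\end{definition}

\begin{example}
The algebra of the Coppersmith--Winograd tensor~\cite{BL} comes from a single nondegenerate symmetric form in $d\ge2$ variables.
A nonzero prolongation would make this form vanish on $U\times V$ for a hyperplane $U$, so the core is zero.
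\end{example}

Fix $0<\varepsilon\le10^{-3}$. We call $\cW$ \emph{exceptional} if it has a prolongation of rank at least $\varepsilon d$. Put
\[
\sigma=\left(\tfrac12-2\varepsilon\right)d^2-4d .
\]

\begin{lemma}\label{lem-core}
Let $e\le0.6\,d$. Among the $e$-dimensional subspaces of $\mathcal{B}$,
\begin{enumerate}
\item the exceptional ones form a set of size at most $em-\varepsilon d^3/13+O(d^2)$;
\item the non-exceptional ones with a core of dimension $f$ form a set of size at most $e(m-e)-f\sigma+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varphi$ be a prolongation of rank $\rho\le e$ with kernel $U$.
In both cases the defining identity gives $\varphi_u(v,w)=0$ for all $u\in V$ and $v,w\in U$.
So $\cW$ contains $\rho$ independent forms which vanish on $U\times U$, where $U$ has codimension $\rho$.

Suppose $\rho\ge\varepsilon d$. Choose $U$, then these $\rho$ forms, then the remaining $e-\rho$ forms of a basis.
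This gives size at most $d^2+em-\rho\binom{d-\rho}{2}$.
Since $d-\rho\ge0.4\,d$, the first claim follows.

If $\cW$ is not exceptional, its core has a basis of forms each of which vanishes on $U\times U$ for some $U$ of codimension $\lfloor\varepsilon d\rfloor$.
The set of such forms has size at most $2\varepsilon d^2+2$.
The $e$-dimensional subspaces containing a given core form a set of size at most $(e-f)(m-e)+2$.
The total is at most $e(m-e)-f(m-e-2\varepsilon d^2-2)+2$, and the last bracket is at least $\sigma$.
\end{proof}

\section{Commutative algebras}

\subsection{Generators of ideals}

Let $S=k[x_1,\dots,x_d]$, $V=S_1$ and $\fm=(x_1,\dots,x_d)$.
A local algebra of dimension $n$ and embedding dimension $d$ has the form $S/I$ with $\fm^n\subset I\subset\fm^2$.
Its second layer $W=\fm^2/(I+\fm^3)$ defines a space $\cW$ of symmetric forms on $V$. We write
\[
E=n-1-d,\qquad t=\dim(I+\fm^3)/I=E-e .
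\]

\begin{lemma}\label{lem-ideals}
We have $\dim I/\fm I\le M-e+\min\{O(n^{3/2}),\,f(f+t)\}$. If $f=0$, then $t=0$.
\end{lemma}
\begin{proof}
Let $J$ be the ideal of lowest-degree forms of elements of $I$, and $h_j=\dim S_j/J_j$.
Lifts of generators of $J$ span $I/\fm I$.
The ideal $J$ needs $M-e$ generators of degree $2$, and at most $c_j=\dim S_j/VJ_{j-1}$ generators of degree $j\ge3$.
By Lemma~\ref{lem-macaulay}, $\sum_{j\ge3}c_j=O(n^{3/2})$.

Let $Z\subset S_2$ be the annihilator of the core; it has codimension $f$.
Every functional on $S_3/VJ_2$ is a prolongation of $\cW$, so $VZ\subset VJ_2$.
Choose $X\subset V$ with $\dim X\le f$ and $XV+Z=S_2$.
For $j\ge3$ we get $S_j=XS_{j-1}+VJ_{j-1}$.
Hence $c_3\le f^2$ and $c_j\le fh_{j-1}$ for $j\ge4$, and these bounds sum to $f(f+t)$.
If $f=0$, then $h_3\le c_3=0$, so $t=0$.
\end{proof}

\subsection{Main theorem}

Let $\mathbf{L}_{n,d}\subset\mathbf{C}_n$ be the set of local algebras of embedding dimension $d$ whose maximal ideal has cube zero. Put
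\[
D(n)=2n-1+\max_{0\le d<n}\ (n-1-d)\,\frac{d(d+3)}{2}=\frac{2}{27}n^3+\frac19n^2+O(n).
\]

\begin{theorem}\label{thm-algebras}
For all large $n$ we have $\dim\mathbf{C}_n=D(n)$, and the complement of $\bigcup_d\mathbf{L}_{n,d}$ has dimension at most $D(n)-n^2/20$.
In particular, every irreducible component of larger dimension is the closure of some $\mathbf{L}_{n,d}$.
\end{theorem}
\begin{proof}
We start with local algebras of embedding dimension $d$.
Such a point of $\mathbf{C}_n$ together with $d$ generators of its maximal ideal is the same as an ideal $I$ together with a linear isomorphism $S/I\to k^n$.
So a family of ideals of dimension $h$, closed under isomorphism of quotients, corresponds to a subset of $\mathbf{C}_n$ of dimension $h+n^2-d(n-1)$.

The ideals with $t=0$ form a Grassmannian of dimension $E(M-E)$, provided $E\le M$.
Thus $\mathbf{L}_{n,d}$ is irreducible of dimension
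\[
E(M-E)+n^2-d(n-1)=2n-1+E\,\frac{d(d+3)}{2}.
\]
The maximum over $d$ is $D(n)$, attained at $d=2n/3+O(1)$.

For an arbitrary $I$, choose a chain of ideals $I+\fm^3=I_0\supset I_1\supset\dots\supset I_t=I$ with one-dimensional quotients.
The ideal $I_0$ is determined by $\cW$, and $I_{i+1}$ is determined by a hyperplane in $I_i/\fm I_i$.
Each $I_i$ has the same space $\cW$, with $i$ in place of $t$.
If $\cW$ ranges over a set of size $P$, then Lemma~\ref{lem-ideals} gives
\begin{equation}\label{eqn-ideals}
h\le P+t(M-e)+\min\Big\{O(n^{5/2}),\ \sum_{i<t}f(f+i)\Big\}.
\end{equation}

Take $\varepsilon=10^{-3}$.
With $P\le eM$, inequality~\eqref{eqn-ideals} gives $h\le Ed^2/2+O(n^{5/2})$.
If $|d-2n/3|>\varepsilon n$, this is $\frac{2}{27}n^3-\Omega(n^3)$.
So let $|d-2n/3|\le\varepsilon n$. Then $e\le E\le0.6\,d$.
For exceptional $\cW$, Lemma~\ref{lem-core} again gives $h\le\frac{2}{27}n^3-\Omega(n^3)$.

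There remain the non-exceptional $\cW$ with $t>0$, and hence $f\ge1$.
Since $f+t\le E$, the sum in~\eqref{eqn-ideals} is at most $fE^2/2$. By Lemma~\ref{lem-core},
\[
h\le E(M-e)-f\sigma+\tfrac12fE^2+2\le E(M-E)-f\left(\sigma-\tfrac32E^2\right)+2,
\]
where we used $E(E-e)\le E^2\le fE^2$.
In the present range $\sigma-\frac32E^2\ge0.052\,n^2$ for large $n$.
This proves the theorem for local algebras.

In particular, for every $\nu\ge1$ the local algebras form a subset of $\mathbf{C}_\nu$ of dimension $\nu^2+\Delta(\nu)$, where $\Delta(\nu)=\frac{2}{27}\nu^3-\frac89\nu^2+O(\nu)$.
Products of at least two local algebras of dimensions $n_i$ form a set of dimension at most $n^2+\sum_i\Delta(n_i)$.
We have $n^3-\sum n_i^3\ge n(n^2-\sum n_i^2)$ and $n^2-\sum n_i^2\ge2n-2$, so
\[
\Delta(n)-\sum_i\Delta(n_i)\ge\left(\tfrac{2}{27}n-\tfrac89\right)(2n-2)-O(n)\ge n^2/20 . \qedhere
\]
\end{proof}

\subsection{Strassen's equations and Hilbert schemes}

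\begin{corollary}
For all large $n$ the following hold.
\begin{enumerate}
\item $\dim\mathbf{S}_n=D(n)+2n^2-2n$, and a general tensor in any component of this dimension has border rank at least $(\frac{2}{45}-o(1))n^2$.
\item $\dim\mathbf{Hilb}_n(\mathbb{A}^N)=D(n)+nN-n^2$ for every $N\ge n-1$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $A$ be an algebra and $F,G,H\in\GL(A)$.
The map $H(Fx\cdot Gy)$ has an identity element iff $Fx=b^{-1}H^{-1}x$ and $Gy=a^{-1}H^{-1}y$ for some units $a,b$, and then it is again an algebra.
So the fibres of $\GL_n^3\times\mathbf{C}_n\to\mathbf{S}_n$ have dimension $n^2+2n$, which gives $\dim\mathbf{S}_n$.

A general point of a largest component restricts to a general symmetric map $V\times V\to W$ with $d\sim2n/3$ and $e\sim n/3$.
These maps form a space of dimension $eM$, while the $d\times d\times e$ tensors of border rank at most $r$ form a variety of dimension at most $r(2d+e)$.
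Hence $r\ge eM/(2d+e)$.

Finally, a point of $\mathbf{C}_n$ with $N$ generators is the same as a point of the Hilbert scheme with a basis of its coordinate ring.
For $N\ge n-1$ the generating tuples form a nonempty open subset of $A^N$.
\end{proof}

\section{Finite $p$-groups}

Let $F$ be the free group of rank $d$, with lower central series $\gamma_j$.
For a normal subgroup $N$ put $N^*=N^p[N,F]$. Let $\Phi=F^*$ and $V=F/\Phi$.
We call $N$ \emph{admissible} if it is normal, has $p$-power index and is contained in $\Phi$.
The groups $F/N$ are exactly the finite $p$-groups with $d$ as the minimal number of generators, and $F/N$ has $p$-class at most $2$ iff $N\supset\Phi^*$.
The normal subgroups of $F$ of index $p$ in $N$ correspond to hyperplanes in $N/N^*$. We write $r(N)=\dim N/N^*$.

Throughout this section $R$ is an admissible subgroup of index $p^n$, and $E=n-d$.

\subsection{Relations}

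Let $N$ be admissible.
In the free Lie ring $\fF=\bigoplus\gamma_j/\gamma_{j+1}$ it defines the graded ideal $J=\bigoplus(N\cap\gamma_j)\gamma_{j+1}/\gamma_{j+1}$.
The quotient $\fL=\fF/J$ is the Lie ring of the lower central series of $F/N$.
Let $\bar J$ be the image of $J$ in $\ff=\fF/p\fF$, and put
\[
\fg=\ff/\bar J,\qquad\fc=\ff/[\bar J,\ff],\qquad c(N)=\sum_{j\ge3}\dim\fc_j .
\]
Then $\fc$ is a central extension of $\fg$, with $\fc_1=V$ and $\fc_2=\Lambda^2V$.
The bracket $V\times V\to W=\fg_2$ defines a space $\cW$ of alternating forms, and $\fc_3$ depends only on $\cW$.

For an operator $\theta$, let $\mu(\theta)$ be the largest dimension of an eigenspace over $\overline{\mathbb{F}}_p$.
This number does not increase on passing to an invariant subspace or a quotient, and it is subadditive in extensions.

\begin{lemma}\label{lem-relations}
Let $N$ be admissible of index at most $p^n$.
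\begin{enumerate}
\item $r(N)\le M+c(N)$.
\item If $N\gamma_2=\Phi$, then $r(N)\le M+c(N)-\log_p[\Phi:N]$.
\item An automorphism of $F/N$ which acts on $V$ as $\theta$ induces an operator on $N/N^*$ whose eigenspaces have dimension at most $\mu(\Lambda^2\theta)+n+c(N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Filter $N/N^*$ by the images of $N\cap\gamma_j$. The filtration is finite, because $F/N^*$ is a finite $p$-group.
The associated graded space is a quotient of $Q=J/(pJ+[J,\fF])$.
The kernel of $J/pJ\to\bar J$ is isomorphic to the subgroup of $\fL$ annihilated by $p$, which has dimension $\dim\fg$.
So $Q$ surjects onto $\bar J/[\bar J,\ff]$ with a kernel of dimension at most $\dim\fg$.
As $\dim\bar J/[\bar J,\ff]=\dim\fc-\dim\fg$, we get $r(N)\le\dim\fc=M+c(N)$.

If $N\gamma_2=\Phi$, then $J_1=p\fF_1$, so $p\fF_j\subset[J,\fF]$ for all $j\ge2$.
The kernel above then has dimension $d$. Also $\fL=\fg$, so $\dim\fg=d+\log_p[\Phi:N]$. This gives the second claim.

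For the third, lift the automorphism to an endomorphism of $F$. It preserves $N$, $N^*$ and all $\gamma_j$.
Two lifts differ modulo $N^*$ by a homomorphism $F\to N/N^*$, which vanishes on $\Phi$, so they induce the same operator on $N/N^*$.
The space $Q$ has an invariant filtration in which one factor is $\bar J_2\subset\Lambda^2V$ and the others have total dimension at most $\dim\fg+c(N)$.
\end{proof}

Let $Z\subset\Lambda^2V$ be the annihilator of the core of $\cW$. It contains $\bar J_2$ and has codimension $f$.
The next lemma is the point where the core replaces the whole second layer in the argument of Sims.

\begin{lemma}\label{lem-span}
Let $X$ be a subspace of $V$, possibly after extension of scalars, with $\Lambda^2X+Z=\Lambda^2V$.
Then $\fc_j=[X,\fc_{j-1}]$ for all $j\ge3$. Consequently,
\[
\dim\fc_3\le f\dim X,\qquad\dim\fc_j\le\dim\fg_{j-1}\cdot\dim X\quad(j\ge4).
\]
There is always such an $X$ with $\dim X\le2f$.
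\end{lemma}
\begin{proof}
For a functional $\lambda$ on $\fc_3$, the map $\varphi_u(v,w)=\lambda([u,[v,w]])$ is a prolongation of $\cW$.
Hence $[V,Z]=0$, and $Z$ is central in $\fc$.
Let $H$ be the subalgebra generated by $X$, so that $\fc_2=H_2+Z$.

We show by induction that $\fc_j=H_j$ for $j\ge3$.
The space $\fc_j=[V,H_{j-1}]$ is spanned by the elements
\[
[v,[x,h]]=[[v,x],h]+[x,[v,h]],\qquad v\in V,\ x\in X,\ h\in H_{j-2}.
\]
The first term lies in $[H_2+Z,H_{j-2}]\subset H_j$, and the second in $[X,\fc_{j-1}]=[X,H_{j-1}]=H_j$.
The dimension bounds follow because $Z$ and $\bar J$ are central in $\fc$.
For the last claim, span $\Lambda^2V/Z$ by $f$ decomposable elements.
\end{proof}

We now describe how subgroups are counted. Put $R_1=R\gamma_2$ and $R_2=R\gamma_2^p\gamma_3$, and write
\[
[\Phi:R_1]=p^u,\qquad[R_1:R_2]=p^e,\qquad[R_2:R]=p^t,\qquad u+e+t=E .
\]
Here $R_1/R_2\cong W$.
Choose a chain $R_2=N_0\supset\dots\supset N_t=R$ of normal subgroups with quotients of order $p$.
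Every $N_i$ has the same $u$ and $\cW$ as $R$, and satisfies $\sum_{j\ge3}\dim\fg_j\le i$.

There are at most $p^{du}$ choices for $R_1$, since $\Phi/\gamma_2\cong\mathbb{Z}^d$.
The subgroup $R_2$ is the kernel of a map $R_1/R_1^*\to W$ whose restriction to the image of $\gamma_2$ is given by $\cW$.
This image has codimension $d$, so there are at most $p^{de}$ choices for $R_2$.
Therefore, if $\cW$ ranges over a set of size $P$ and $r(N_i)\le r_i$, the subgroups $R$ form a set of size at most
\begin{equation}\label{eqn-count}
du+de+P+\sum_{i<t}r_i .
\end{equation}

\subsection{Discarding irregular groups}

The following lemma is a variant of estimates of Sims~\cite{Sims}.

\begin{lemma}\label{lem-sims}
Let $d+e\le n$. One can assign to each $e$-dimensional space $\cW$ of alternating forms an integer $0\le s\le\min(d,e)$ so that
\begin{enumerate}
\item the spaces with a given $s$ form a set of size at most $(e-s)d^2/2+O(n^{11/4})$;
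\item over $\overline{\mathbb{F}}_p$ there is $X\subset V$ whose brackets span $W$, with $\dim X\le s+O(n^{3/4})$;
\item $\dim\fc_3\le se-s^2/2+O(n^{7/4})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Brackets are taken in $W$ until further notice.
Choose $X_0\subset V$ maximizing $\dim[X_0,X_0]-n^{1/4}\dim X_0$. Then $\dim X_0\le n^{3/4}$.
Let $s_0$ be the dimension of $W'=W/[X_0,X_0]$, and let $s=\min(s_0,d)$.

By maximality, the image of $[Y,Y]$ in $W'$ has dimension at most $n^{1/4}\dim Y$ for every $Y\subset V$.
Split a basis of $V$ into $O(\sqrt n)$ blocks of size $O(\sqrt n)$.
On the span of any two blocks, the bracket with values in $W'$ is a matrix with $O(n)$ rows and columns and of rank $O(n^{3/4})$.
So the possible maps $\Lambda^2V\to W'$ form a set of size $O(n\cdot n^{7/4})$.
The other $e-s_0$ coordinates of the bracket contribute at most $d^2/2$ each. This proves the first claim.

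Extend scalars to $\overline{\mathbb{F}}_p$.
Choose $x_1,x_2,\dots$ successively so that $\dim\sum_{l\le i}[x_l,V]$ is as large as possible at each step.
For some $i\le\lceil\sqrt n\rceil$ the increase is at most $\sqrt n$.
Apply Lemma~\ref{lem-flanders} to the maps $[y,\cdot\,]$ from $V$ to $W/\sum_{l<i}[x_l,V]$.
It gives a subspace $U$ of codimension at most $\sqrt n$ with $[V,U]\subset\sum_{l\le i}[x_l,V]$.
Let $X'$ be the span of $X_0$, of $x_1,\dots,x_i$ and of a complement of $U$.
Then $\dim X'=O(n^{3/4})$ and $[X',V]=W$.

Put $W_0=[X',X']$ and choose $v_1,\dots,v_\ell$ so that the spaces $W_i=W_{i-1}+[X',v_i]$ increase strictly up to $W_\ell=W$.
Then $\ell\le s$, and $X=X'+\langle v_1,\dots,v_\ell\rangle$ satisfies the second claim.

By Lemma~\ref{lem-span}, $\fc_3=[X,W]$, where the bracket is now taken in $\fc$.
Modulo the subspace $[X',W]$, which has dimension $O(n^{7/4})$, the Jacobi identity gives $[v_j,[x,v_i]]\equiv[v_i,[x,v_j]]$ for $x\in X'$.
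So the quotient is spanned by the spaces $[v_i,W_i]$.
Its dimension is at most $\sum_{i\le\ell}(e-\ell+i)\le se-s^2/2+n$.
\end{proof}

Put $\eta=\varepsilon^2/1000$. We call $R$ \emph{regular} if
\begin{enumerate}
\item $|d-2n/3|\le\eta n$ and $s\le\eta n$;
\item $\cW$ is not exceptional;
\item every automorphism of $F/R$ has an eigenspace of codimension less than $\varepsilon d$ on $V\otimes\overline{\mathbb{F}}_p$.
\end{enumerate}

\begin{lemma}\label{lem-irregular}
There is $\kappa=\kappa(\varepsilon)>0$ such that, for large $n$ and every $d$, the number of irregular $R$ is at most $p^{(2/27-\kappa)n^3}$.
\end{lemma}
\begin{proof}
\emph{The first condition.}
Lemmas~\ref{lem-relations}, \ref{lem-span} and~\ref{lem-sims} give $r(N_i)\le d^2/2+se-s^2/2+si+o(n^2)$.
Since $t\le E-e$, the bound~\eqref{eqn-count} is at most
\[
\tfrac12(E-s)d^2+\tfrac12s(E^2-e^2)-\tfrac12s^2(E-e)+o(n^3).
\]
The main term does not increase with $e$ for $e\ge s$. So it is at most
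\[
\psi=\tfrac12(E-s)(d^2+sE)=\tfrac12\left(Ed^2+s(E^2-d^2)-s^2E\right).
\]
For $d\ge n/2$ we have $\psi\le Ed^2/2\le\frac{2}{27}n^3$, with equality throughout only for $d=2n/3$ and $s=0$.
For $n/4\le d\le n/2$ we have $\psi\le(E^2+d^2)^2/(8E)$. This is a convex function of $d$, and it is less than $0.066\,n^3$ at both ends.
For $d\le n/4$ the function $\psi$ increases with $s\le d$, so $\psi\le dn(n-2d)/2\le n^3/16$.
By compactness, the subgroups violating the first condition form a set of size $\frac{2}{27}n^3-\Omega(n^3)$.

From now on assume the first condition.
The subspace $X$ from Lemma~\ref{lem-sims} serves for every admissible $N\supset R$, so all of these satisfy $c(N)\le2\eta n^2$.

\emph{The second condition.}
We have $e\le E\le0.6\,d$.
For exceptional $\cW$, Lemma~\ref{lem-core} shows that~\eqref{eqn-count} is at most
\[
Ed^2/2-\varepsilon d^3/13+2\eta n^3+O(n^2)\le\tfrac{2}{27}n^3-\Omega(n^3).
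\]

\emph{The third condition.}
Let $\alpha$ be an automorphism of $F/R$ whose action $\theta$ on $V$ has all eigenspaces of codimension at least $\varepsilon d$.
Over $\overline{\mathbb{F}}_p$ take a maximal system $v_1,\dots,v_a$ such that $v_1,\dots,v_a,\theta v_1,\dots,\theta v_a$ are linearly independent, and let $U$ be their span.
By maximality, $\theta v\in U+\langle v\rangle$ for all $v\notin U$.
So either $2a\ge d-1$, or $(\theta-\lambda)V\subset U$ for some scalar $\lambda$. In both cases $a\ge\varepsilon d/2$.
For every scalar $\lambda$, the operator $\Lambda^2\theta-\lambda$ is injective on the span of the $v_i\wedge v_j$.
Hence $\mu(\Lambda^2\theta)\le d^2/2-\varepsilon^2d^2/10$ for large $n$.

Refine the lower $p$-central series of $F/R$ to a chain $\Phi=K_0\supset\dots\supset K_l=R$ in which $K_{i+1}\supset K_i^*$ and $K_i/K_{i+1}$ is a simple $\mathbb{F}_p[\alpha]$-module.
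Let $\delta_i$ be its dimension, and let $\alpha_i$ be the induced automorphism of $F/K_i$.
By Lemma~\ref{lem-relations}, the eigenspaces of $\alpha_i$ on $K_i/K_i^*$ have dimension at most
\[
\mu_0=d^2/2-\varepsilon^2d^2/10+n+2\eta n^2 .
\]
Suppose $K_i$, $\alpha_i$ and $\delta_i$ are given.
There are at most $p^{\delta_i}$ simple modules of dimension $\delta_i$, and at most $p^{\delta_i\mu_0}$ homomorphisms from $K_i/K_i^*$ to each of them.
This bounds the number of choices for $K_{i+1}$.
There are at most $p^{d\delta_i}$ choices for $\alpha_{i+1}$.
Finally, there are at most $p^{d^2}$ choices for $\alpha_0$, and at most $2^E$ sequences $(\delta_i)$.
So the subgroups in question form a set of size at most $E\mu_0+O(n^2)$, which is $\frac{2}{27}n^3-\Omega(n^3)$ by the choice of $\eta$.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{thm-groups}
There is $n_0$ such that, for all primes $p$ and all $n\ge n_0$, at most $p^{-n^2/20}g(p^n)$ isomorphism classes of groups of order $p^n$ have $p$-class greater than $2$.
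Moreover, uniformly in $p$,
\[
\log_pg(p^n)=\frac{2}{27}n^3-\frac49n^2+o(n^2).
\]
\end{theorem}
\begin{proof}
Let $G$ have order $p^n$ and minimal number of generators $d$.
There are $|\GL(V)|\,p^{dE}$ surjections $F\to G$, so the number of $R$ with $F/R\cong G$ is
\begin{equation}\label{eqn-orbit}
|\GL(V)|\,p^{dE}/|\operatorname{Aut}G| .
\end{equation}
At most $p^{dE}$ automorphisms act trivially on $V$, with equality if $G$ has $p$-class at most $2$.
Since $\dim\Phi/\Phi^*=M$, we recover Higman's bound~\cite{Higman}
\begin{equation}\label{eqn-higman}
\log_pg(p^n)\ge E(M-E)-d^2\qquad\text{for every $d$ with $E\le M$.}
\end{equation}
The maximum of the right-hand side is $\frac{2}{27}n^3-\frac49n^2+O(n)$.
By Lemma~\ref{lem-irregular}, the classes that have an irregular presentation make up at most a $p^{-n^2}$ fraction of all classes, and we discard them.

Let $G=F/R$ with $R$ regular.
An eigenvalue whose eigenspace has dimension greater than $d/2$ lies in $\mathbb{F}_p$.
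So every automorphism acts on $V$ as a scalar plus a map of rank less than $\varepsilon d$, and there are at most $p^{2\varepsilon d^2+1}$ such operators.
By~\eqref{eqn-orbit},
\begin{equation}\label{eqn-rigid}
\text{each remaining class is presented by at least $p^{d^2-2\varepsilon d^2-3}$ regular subgroups.}
\end{equation}

We now count the regular $R$ for which $F/R$ has $p$-class greater than $2$.
By Lemma~\ref{lem-core}, with $m=M-d$, we can take $de+P\le e(M-e)-f\sigma+2$ in~\eqref{eqn-count}.
By Lemma~\ref{lem-span}, $c(N_i)\le2f(f+i)$. Since $f+t\le E$, we get $\sum_{i<t}c(N_i)\le fE^2$.

Suppose first that $u=0$. Then $\fL=\fg$.
If $f=0$, then $\fg_3=0$, and $F/R$ has $p$-class at most $2$. So $f\ge1$.
The second part of Lemma~\ref{lem-relations} gives $r(N_i)\le M-e-i+c(N_i)$.
As $e+t=E$, the bound~\eqref{eqn-count} is at most
\begin{align*}
E(M-e)-\tfrac12t^2+fE^2-f\sigma+O(n)
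&=E(M-E)+\left(Et-\tfrac12t^2\right)+fE^2-f\sigma+O(n)\\
&\le E(M-E)-f\left(\sigma-\tfrac32E^2\right)+O(n).
\end{align*}
Now suppose that $u\ge1$. The first part of Lemma~\ref{lem-relations} shows that~\eqref{eqn-count} is at most
\[
du+(E-u)M-f(\sigma-E^2)+2\le E(M-E)-(M-d-E^2)+2 .
\]
Here we used $\sigma\ge E^2$.
For regular $R$ and large $n$, both $\sigma-\frac32E^2$ and $M-d-E^2$ exceed $0.054\,n^2$, while $2\varepsilon d^2<0.001\,n^2$.
By~\eqref{eqn-rigid}, the number of remaining classes of $p$-class greater than $2$ with a given $d$ is at most
\[
p^{E(M-E)-d^2-0.053\,n^2+O(n)} .
\]
Comparing with~\eqref{eqn-higman} and summing over $d$ proves the first statement.

There are at most $p^{E(M-E)+2}$ admissible $R$ containing $\Phi^*$.
By~\eqref{eqn-rigid}, the remaining classes of $p$-class at most $2$ with a given $d$ number at most $p^{E(M-E)-d^2+2\varepsilon d^2+5}$.
Hence
\[
\log_pg(p^n)\le\frac{2}{27}n^3-\frac49n^2+2\varepsilon n^2+O(n)
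\]
for large $n$. Since $\varepsilon>0$ can be taken arbitrarily small, the second statement follows.
\end{proof}

\end{document}
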